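# Griffith's criterion and local symmetry for arbitrary variational crack evolutions in the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Francfort–Marigo model of brittle fracture replaces Griffith's crack-tip criterion by global stability and one global energy balance. Recovering the criterion has required assuming that the crack grows along regular arcs. We remove this assumption in the plane, for both isotropic linearized elasticity and antiplane shear. At almost every interior point where the crack grows continuously, the solution has a unique blow-up at the moment that point breaks. This blow-up is the classical tip field with exactly the critical stress intensity factor. In elasticity it is of pure mode I, which is the principle of local symmetry. The crack is not assumed to be smooth, closed or connected.

## 1. Introduction

### Setting

Let $\Omega\subset\Omega'\subset\mathbb R^2$ be bounded Lipschitz domains. We write $\mathcal H$ for one-dimensional Hausdorff measure. Inclusions between cracks are understood up to $\mathcal H$-null sets. We treat two cases together.

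* **(E) Elasticity.** Here $u$ is $\mathbb R^2$-valued, $X=GSBD^2$, and $e(u)$ is the symmetric gradient. The energy density is $Q(\xi)=\mu|\xi|^2+\frac\lambda2(\operatorname{tr}\xi)^2$, with $\mu>0$ and $\lambda+\mu>0$.
* **(A) Antiplane shear.** Here $u$ is scalar, $X=GSBV^2$, $e(u)=\nabla u$ and $Q(\xi)=\frac\mu2|\xi|^2$.

A *rigid motion* is an affine map $a$ with $e(a)=0$. Put $\|\xi\|^2=\int_\Omega Q(\xi)$, with scalar product $\langle\cdot,\cdot\rangle$. The toughness is normalized to $1$.

A *quasistatic evolution* with load $g$ consists of rectifiable Borel sets $\Gamma(t)\subset\Omega'$ of finite length and fields
$$u(t)\in\mathcal A(t):=\{v\in X(\Omega'):v=g(t)\text{ on }\Omega'\setminus\overline\Omega\},\qquad 0\le t\le T,$$
with the following properties.

* **Irreversibility.** $\Gamma(t)$ is nondecreasing and $J_{u(t)}\subset\Gamma(t)$.
* **Stability.** $\|e(u(t))\|^2\le\|e(v)\|^2+\mathcal H(J_v\setminus\Gamma(t))$ for all $v\in\mathcal A(t)$.
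* **Energy balance.** The energy $\mathcal E(t)=\|e(u(t))\|^2+\mathcal H(\Gamma(t))$ satisfies $\mathcal E(t)=\mathcal E(0)+2\int_0^t\langle e(u),e(\dot g)\rangle$.

We assume that $g(t)\in X(\Omega')$, that $J_{g(t)}\subset\Gamma(0)$, and that $t\mapsto e(g(t))$ is absolutely continuous in $L^2$, with derivative denoted $e(\dot g)$. This includes the usual case $g\in W^{1,1}(0,T;H^1)$. The model is due to Francfort and Marigo [FM]. Existence was proved by Francfort and Larsen [FL] in case (A), and by Friedrich and Solombrino [FS] in case (E).

The *breaking time* of $x\in\Gamma(T)$ is $\tau(x)=\inf\{t\in\mathbb Q\cup\{T\}:x\in\Gamma(t)\}$. Thus $\{\tau<t\}\subset\Gamma(t)\subset\{\tau\le t\}$. The *continuously grown crack* is
$$\Gamma_c=\{x\in\Gamma(T):\mathcal H(\{\tau=\tau(x)\})=0\}.$$
The rest of $\Gamma(T)$ consists of the initial crack and of the pieces created instantaneously at the countably many jump times.

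Let $\kappa=\frac{\lambda+3\mu}{\lambda+\mu}$ and $E'=\frac{8\mu}{\kappa+1}$. In polar coordinates, with $|\theta|<\pi$, define
$$U_*=\frac{\sqrt{E'}}{2\mu}\sqrt{\frac r{2\pi}}\,(\kappa-\cos\theta)\Big(\cos\frac\theta2,\sin\frac\theta2\Big)\ \text{ in (E)},\qquad U_*=2\sqrt{\frac r{\pi\mu}}\,\sin\frac\theta2\ \text{ in (A)}.$$
The stress intensity factors are $K_I^2=E'$, $K_{II}=0$ in (E), and $K_{III}^2=2\mu$ in (A). In both cases the energy release rate equals the toughness.

### Results

**Theorem 1.** *Let $(u,\Gamma)$ be any quasistatic evolution. For $\mathcal H$-a.e. $x\in\Gamma_c\cap\Omega$ there are an orthonormal frame, a sign, and rigid motions $a_r$ with the following property. Put $t=\tau(x)$ and $u_r=r^{-1/2}u(t,x+r\,\cdot)-a_r$. Then, as $r\to0$,*
$$u_r\to\pm U_*\ \text{ locally in measure},\qquad e(u_r)\to\pm e(U_*)\ \text{ in }L^2_{\rm loc}(\mathbb R^2),$$
$$\mathcal H\llcorner\tfrac{\Gamma(t)-x}{r}\ \overset{*}{\rightharpoonup}\ \mathcal H\llcorner\big((-\infty,0]\times\{0\}\big).$$

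So $x$ is a crack tip when it breaks, and Griffith's equality holds there. In case (E) the principle of local symmetry $K_{II}=0$ of Goldstein and Salganik [GS] also holds. The sign is undetermined because the model is invariant under $(u,g)\mapsto(-u,-g)$.

**Corollary 2.**

1. *Up to a null set, $\Gamma_c\cap\Omega$ is a countable union of sets, each of which lies on a $C^1$ arc and has $\tau$ strictly monotone along that arc.*
2. *If some evolution has $\mathcal H(\Gamma_c\cap\Omega)>0$, then $U_*$ minimizes $\int Q(e(v))+\mathcal H(J_v)$ under all compactly supported perturbations.*

In case (A), $U_*$ is a minimizer [BD], and its translates $U_*(\cdot-te_1)$ give an evolution with continuous growth. In case (E), the minimality of $U_*$ is open [LLN]. If it fails, Corollary 2 shows that all interior growth occurs by jumps.

### Previous results

Dal Maso and Toader [DT, §8] derived Griffith's criterion in case (A), assuming that the crack grows along finitely many $C^2$ arcs. Later results assume similar structure [DRST], or impose regularity on the admissible cracks [ALL]. Chambolle, Francfort and Marigo [CFM] related local symmetry to stability and energy balance for regular crack paths.

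For a fixed closed connected crack with a tip, Chambolle and Lemenant [CL] constructed the stress intensity factor in case (A). Babadjian, Chambolle and Lemenant [BCL] studied the energy release rate in case (E). Babadjian and Giacomini [BG] constructed planar antiplane evolutions with closed cracks.

The strongest static results are from 2026. The Mumford–Shah conjecture was solved in [De, O]. Labourie, Lemenant and Nahon [LLN] classified the global Griffith minimizers with connected crack, and in particular excluded mode II tips. They also studied blow-ups of equilibria along connected cracks.

The results on minimizers do not apply directly to $u(t)$, which is minimal only with respect to *adding* crack. To my knowledge, it was not known for general evolutions even that continuous growth takes place at tips.

### Method

We use the idea by which Feldman, Kim and Požár [FKP] proved the dynamic contact angle condition almost everywhere for energy solutions of a droplet model. One undoes part of the recent motion on a Vitali family of balls. The result is tested against stability at an *earlier* time and compared with the energy balance.

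For cracks, this shows that what was created during $(t-\delta,t]$ may be healed in a comparison argument, with error $O(\delta^{3/2})$ (Section 3). To exploit this in a disc of radius $r$, the crack in that disc must be much younger than $r^{2/3}$. A priori $\tau$ is only measurable, so this is the main difficulty. We resolve it by a multiscale count of tips (Sections 4–7).

## 2. Notation and tools

A *pair* $(u,K)$ consists of $u\in X$ and a rectifiable set $K\supset J_u$ of locally finite length. For an open disc $B$ and $K_0\subset K$, define the *defect*
$$D(B;K_0)=\sup_{v\in X,\ \{v\ne u\}\Subset B}\Big\{\int_B\big(Q(e(u))-Q(e(v))\big)+\mathcal H(B\cap K\setminus K_0)-\mathcal H(B\cap J_v\setminus K_0)\Big\}\ge0 .$$
Then
$$D(B):=D(B;\emptyset)\le D(B;K_0)+\mathcal H(B\cap K_0).\tag{2.1}$$
We write $D_t$ for the defect of $(u(t),\Gamma(t))$.

A pair is *stable* in an open set $O$ if $D(B;K)=0$ for all $B\Subset O$. Each $(u(t),\Gamma(t))$ is stable in $\Omega$. Replacing $u$ by $0$ in a disc shows that stable pairs satisfy
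$$\int_{B_r(x)}Q(e(u))\le2\pi r.\tag{2.2}$$
The *density* of $K$ at $x$ is $\lim_{r\to0}\mathcal H(K\cap B_r(x))/2r$.

We use four published results. Their scalar versions follow by considering $(u,0)$.

**(T1)** [CCS] Let $P$ be a bounded Lipschitz domain and $u\in X(P)$. There are $\omega\subset P$ and $v\in H^1(P)$ with $u=v$ off $\omega$ and
$$\mathcal H(\partial^*\omega)+|\omega|^{1/2}\le C\mathcal H(J_u),\qquad\int_P|e(v)|^2\le C\int_P|e(u)|^2 .$$
The constant is invariant under dilations of $P$.

**(T2)** [CC2] Let $O$ be bounded and open, and let $\int_OQ(e(u_n))+\mathcal H(J_{u_n})$ be bounded. Along a subsequence, $u_n\to u\in X(O)$ a.e. outside the set where $|u_n|\to\infty$; on that set we put $u=0$. Both energy terms are lower semicontinuous on every open subset. If $u_n\to u$ in measure, then $e(u_n)\rightharpoonup e(u)$ in $L^2$.

**(T3)** [CC1] Every $u\in X(B)$ is a limit in measure of fields $u_n\in SBV^2\cap L^\infty$ with $e(u_n)\to e(u)$ in $L^2$ and $\mathcal H(J_{u_n}\triangle J_u)\to0$.

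**(T4)** [CFI, Theorem 2.1] There are $\eta_0,C>0$ such that, if $u\in SBD^2(B_{3r})$ and $\mathcal H(J_u)<\eta_0r$, then some $w\in SBD^2(B_{3r})$ satisfies
$$w=u\text{ off }B_{2r},\qquad J_w\subset J_u\setminus B_r,\qquad\int_{B_{2r}}|e(w)|^2\le C\int_{B_{2r}}|e(u)|^2 .$$

Statement (T4) extends from $SBD^2$ to $X$. Apply it to the approximations in (T3), and take a limit $w$ by (T2). For compact $F\subset J_u\setminus B_r$, lower semicontinuity gives $\mathcal H(J_w\setminus F)\le\mathcal H((J_u\setminus B_r)\setminus F)$. The right side can be made arbitrarily small.

## 3. The healing inequality

Put $m(t)=\mathcal H(\Gamma(t))$.

**Lemma 3.** *Let $s\le t$, $\delta\ge\int_s^t\|e(\dot g)\|$ and $b=m(t)-m(s)$. For finitely many disjoint discs $B_i\Subset\Omega$ of radii $r_i$,*
$$\sum_iD_t(B_i;\Gamma(s))\le C\delta\Big(\big(\textstyle\sum_ir_i\big)^{1/2}+b^{1/2}+\delta\Big).$$

*Proof.* For $s'\in[s,t]$ let $w=u(t)-g(t)+g(s')$ and $\xi=e(u(s'))-e(w)$. The field $u(s')-w$ vanishes outside $\overline\Omega$ and jumps only on $\Gamma(t)$. Stability at time $t$ therefore gives $\langle e(u(t)),\xi\rangle=0$, so $|\langle e(w),\xi\rangle|\le\delta\|\xi\|$.

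Stability at time $s'$ gives $\|e(w)+\xi\|^2\le\|e(w)\|^2+b$. Hence $\|\xi\|^2\le2\delta\|\xi\|+b$, and
$$\|e(u(s'))-e(u(t))\|\le3\delta+\sqrt b.\tag{3.1}$$

In each $B_i$ choose a competitor whose gain $G_i$, the expression inside the supremum defining the defect, is nonnegative. Let $v$ equal these competitors in the discs and $u(t)$ elsewhere. By (2.2) and $G_i\ge0$,
$$\|e(v)-e(u(t))\|^2\le8\pi\sum r_i+2b.\tag{3.2}$$
Test stability at time $s$ with $v-g(t)+g(s)$, and add the energy balance on $[s,t]$. This gives
$$\mathcal E(t)\le\|e(v)\|^2+\mathcal H(\Gamma(s)\cup J_v)+2\int_s^t\langle e(u(s'))-e(v),e(\dot g(s'))\rangle\,ds'+\delta^2 .$$
Outside the discs $J_v\subset\Gamma(t)$, so
$$\sum G_i\le\mathcal E(t)-\|e(v)\|^2-\mathcal H(\Gamma(s)\cup J_v).$$
Now use (3.1) and (3.2), and take suprema. ∎

From now on we relabel time by the continuous, strictly increasing function
$$t\longmapsto t+\int_0^t\|e(\dot g)\|+\mathcal H(\Gamma_c\cap\{\tau\le t\}).$$
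Lemma 3 then holds whenever $\delta\ge t-s$. Moreover, the image of $\mathcal H\llcorner\Gamma_c$ under $\tau$ is bounded by Lebesgue measure. Consequently, a.e. $x\in\Gamma_c$ has the following properties.

* **(P1)** The time $\tau(x)$ is not dyadic, and $m$ is differentiable at $\tau(x)$.
* **(P2)** The set $\Gamma(T)$ has density $1$ and an approximate tangent line at $x$.
* **(P3)** For dyadic $t$, the density of $\Gamma(t)$ at $x$ is $0$ if $t<\tau(x)$, and $1$ if $t>\tau(x)$.

Let $\delta_k=2^{-n_k}$, where $n_0=4$ and $n_{k+1}=\lfloor5n_k/4\rfloor$. Thus $\delta_k^{5/4}\le\delta_{k+1}\le2\delta_k^{5/4}$ and $\delta_{k+1}\le\delta_k/2$. Let $\mathcal P_k$ be the set of $(s,t)\in[0,T]^2$ with
$$s\in\delta_k\mathbb Z,\qquad t\in\delta_{k+1}\mathbb Z,\qquad0\le t-s\le\delta_k.$$

**Lemma 4.** *For $\mathcal H$-a.e. $x\in\Omega$ and all sufficiently large $k$,*
$$D_t(B_r(x);\Gamma(s))\le\delta_k^{1/8}r\qquad\text{for all }(s,t)\in\mathcal P_k\text{ and all }B_r(x)\Subset\Omega.\tag{3.3}$$

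*Proof.* Write $\delta=\delta_k$ and fix $(s,t)$. By Lemma 3, a disjoint family of discs violating the inequality satisfies
$$\sum r_i\le C(\delta^{7/4}+\delta^{7/8}b^{1/2}).$$
By Vitali's lemma, all violating discs are covered by discs whose radii obey the same bound.

There are at most $C\delta^{-5/4}$ elements in $\mathcal P_k$, and $\sum_{\mathcal P_k}b\le C\delta^{-1/4}$. By Cauchy–Schwarz, $\sum_{\mathcal P_k}b^{1/2}\le C\delta^{-3/4}$. So the points where (3.3) fails are covered by discs with total radius at most $C\delta_k^{1/8}$. This is summable in $k$. ∎

## 4. Small cracks stay small

The next lemma is a decay estimate in the style of De Giorgi, Carriero and Leaci. It is important that the estimate has no additive error.

**Lemma 5.** *There are $\varepsilon_0\in(0,\eta_0/3)$ and $C$ with the following property. If $(u,K)$ is stable near $\overline{B_R}$ and $\mathcal H(K\cap B_\rho)\le\varepsilon_0\rho$ for all $\rho\in[r,R]$, then*
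$$\int_{B_r}Q(e(u))\le Cr(r/R)^{1/2}.$$

*Proof.* Solutions of the equilibrium equation without a crack satisfy $\int_{B_\alpha}Q\le C_0\alpha^2\int_{B_1}Q$. Fix $\alpha<1/2$ with $2C_0\alpha^2\le\alpha^{3/2}$. By iteration and (2.2), it suffices to show that $\int_{B_\alpha}Q\le2C_0\alpha^2\int_{B_1}Q$ for stable pairs with $\mathcal H(K\cap B_1)$ small.

Suppose this fails. After multiplying by constants, we obtain $u_n$ with
$$\int_{B_1}Q(e(u_n))=1,\qquad\int_{B_\alpha}Q(e(u_n))>2C_0\alpha^2,\qquad\mathcal H(J_{u_n})\to0 .$$
Each $u_n$ minimizes the elastic energy among competitors whose jump set lies in $J_{u_n}$. By (T1), after subtracting rigid motions and passing to a subsequence, $u_n\to u\in H^1(B_1)$ in measure and $e(u_n)\rightharpoonup e(u)$. The limit solves the equilibrium equation.

Fix a small $h>0$. Along a subsequence there is $\rho\in(0.6,0.9)$ such that $u_n$ has energy at most $Ch$ in the annulus $N=\{||x|-\rho|<4h\}$. Cover $N'=\{\rho<|x|<\rho+h/2\}$ by discs of radius $h$ centred on $\partial B_\rho$, whose triples split into a bounded number of disjoint families. Apply (T4) to these families in turn. We obtain $v_n$ with
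$$v_n=u_n\text{ off }N,\qquad J_{v_n}\subset J_{u_n}\setminus N',\qquad\int_NQ(e(v_n))\le Ch.$$
By (T1), a subsequence converges in measure to some $v\in H^1(B_1)$, equal to $u$ off $N$. By Korn's inequality and Rellich's theorem, it also converges in $L^2(N')$.

Join $v$ inside to $v_n$ outside by a cutoff in $N'$. This creates no new jump, so minimality gives
$$\limsup_n\int_{B_{\rho-4h}}Q(e(u_n))\le\int_{B_{\rho-4h}}Q(e(u))+Ch .$$
By weak convergence, $\limsup_n\int_{B_{1/2}}Q(e(u_n)-e(u))\le Ch$. For small $h$ this contradicts $\int_{B_\alpha}Q(e(u))\le C_0\alpha^2$. ∎

**Lemma 6.** *There are $\varepsilon_1\in(0,1)$ and $C_1\ge1$ with the following property. Let $(u,K)$ be stable near $\overline{B_R}$, let $K_0\subset K$, and put*
$$d(r)=\frac{\mathcal H(K\cap B_r)}r,\qquad d_0(r)=\frac{\mathcal H(K_0\cap B_r)}r,\qquad\Delta(r)=\frac{D(B_r;K_0)}r .$$
*If $d(R)\le\varepsilon_1$ and $d_0,\Delta\le\varepsilon_1$ on $(0,R]$, then*
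$$d(r)\le d_0(r)+C_1\big((r/R)^{1/2}+\Delta(3r)\big)\qquad\text{for all }r\le R/3.\tag{4.1}$$

*Proof.* Let $r_*=\inf\{r:d\le\varepsilon_0\text{ on }[r,R]\}$. Then $r_*\le R\varepsilon_1/\varepsilon_0$, which is at most $R/3$ for small $\varepsilon_1$. If $r_*<3r\le R$, the competitor from (T4) gives
$$\mathcal H(B_r\cap K\setminus K_0)\le D(B_{3r};K_0)+C\int_{B_{3r}}Q(e(u)).$$
Lemma 5 now yields (4.1) for such $r$. If $r_*>0$, it follows that on $(r_*/3,r_*]$
$$d\le\varepsilon_1+C_1\big((\varepsilon_1/\varepsilon_0)^{1/2}+\varepsilon_1\big)\le\varepsilon_0,$$
provided $\varepsilon_1$ is small. This contradicts the definition of $r_*$. ∎

## 5. Minimizers cracked along a line

In this section the coordinates are $z=x+iy$. We put $L=\{y=0\}$ and $\mathbb H=\{y>0\}$, and write $\sigma=DQ(e(U))$ for the stress. A *flat minimizer* is a field $U\in X_{\rm loc}(\mathbb R^2)$ with $J_U\subset L$ such that $(U,J_U)$ has $D(B)=0$ for every disc $B$. Its crack need not be connected.

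**Proposition 7.** *Let $U$ be a flat minimizer.*

1. *There are skew matrices $S^\pm$, equal to zero in case (A), such that $U-S^\pm z$ is globally $\frac12$-Hölder on $\{\pm y>0\}$.*
2. *The set $I=\{U^+=U^-\}\subset L$ where the two traces agree, called the ligament, is closed and connected.*
3. *If $S^+=S^-$, then $I$ is empty, all of $L$, or a half-line. In the last case $U=\pm U_*$, up to a rigid motion, in suitable coordinates centred at the endpoint.*

*Proof.* **Step 1: growth.** The field $U$ solves the equilibrium equation in each half-plane. By Korn's inequality it is $H^1$ on half-discs. Interior estimates and (2.2) give $|e(U)|\le C|y|^{-1/2}$ and $|\nabla^2U|\le C|y|^{-3/2}$. Integrating in $y$ gives $|\nabla U-S^\pm|\le C|y|^{-1/2}$ for constant skew matrices $S^\pm$. This proves (1).

The jump $j=U^+-U^-$ is therefore $bxe_2$ plus a globally $\frac12$-Hölder function, and $b=0$ exactly when $S^+=S^-$. In case (A) the linear term is absent. Also $J_U=L\setminus I$.

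Suppose $\mathcal H(I)=0$. Then $U$ is traction-free in each half-plane. Boundary estimates and (2.2) on large discs give $e(U)=0$. So $j$ is affine, and $I$ has at most one point and is empty if $b=0$. From now on we assume $\mathcal H(I)>0$.

**Step 2: reduction to a harmonic problem.** Given a harmonic map $W$ on $\mathbb H$ that is $H^1$ on half-discs, we define a field $U[W]$ with jump $W|_L$.

In case (A), put $U[W]=\frac12\operatorname{sign}(y)W(x,|y|)$ and $a=\mu/4$.

In case (E), put $a=E'/8$. Take holomorphic $f,h$ on $\mathbb H$ with $(\operatorname{Im}h,\operatorname{Im}f)=2aW$, and extend them by $f(\bar z)=\overline{f(z)}$ and $h(\bar z)=\overline{h(z)}$. Define $U[W]$ by Westergaard's formulas:
$$\begin{aligned}2\mu U_1&=\tfrac{\kappa-1}2\operatorname{Re}f-y\operatorname{Im}f'+\tfrac{\kappa+1}2\operatorname{Im}h+y\operatorname{Re}h',\\2\mu U_2&=\tfrac{\kappa+1}2\operatorname{Im}f-y\operatorname{Re}f'-\tfrac{\kappa-1}2\operatorname{Re}h-y\operatorname{Im}h'.\end{aligned}$$
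Its stress is
$$\begin{aligned}\sigma_{11}&=\operatorname{Re}f'-y\operatorname{Im}f''+2\operatorname{Im}h'+y\operatorname{Re}h'',\\ \sigma_{22}&=\operatorname{Re}f'+y\operatorname{Im}f''-y\operatorname{Re}h'',\\ \sigma_{12}&=\operatorname{Re}h'-y\operatorname{Re}f''-y\operatorname{Im}h''.\end{aligned}$$

In both cases the stress is divergence-free off $L$. The traction $\sigma e_2$ on either side of $L$ equals $2aW_y$ in the sense of distributions. Hence
$$\int\sigma(U[W]):e(\phi)=2a\int_{\mathbb H}\nabla W\cdot\nabla\psi\tag{5.1}$$
whenever $\phi\in H^1(\mathbb R^2\setminus L)$ and $\psi\in H^1(\mathbb H)$ have bounded support and $\phi$ has jump $\psi|_L$.

Now let $W$ be $bxe_2$ plus the Poisson extension of $j-bxe_2$. Then $W-bxe_2$ is globally $\frac12$-Hölder, with gradient $O(y^{-1/2})$. The term $bxe_2$ contributes only a rotation of each half-plane to $U[W]$.

The field $U-U[W]$ has no jump and solves the equilibrium equation in $\mathbb R^2$. Its strain is $O(|y|^{-1/2})$, so interior estimates on large discs show that it is rigid.

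Let $\psi\in H^1(\mathbb H)$ have bounded support, and let $\Psi$ be the Poisson extension of its trace. Normalize $U[\Psi]$ so that it is $O(1/|z|)$ at infinity. By (5.1), its elastic energy is $a\int|\nabla\Psi|^2\le a\int|\nabla\psi|^2$. Compare $U$ with $U+U[\Psi]$, cutting off the second term at a radius tending to infinity. Using (5.1) again, we get
$$0\le a\int_{\mathbb H}\big(|\nabla(W+\psi)|^2-|\nabla W|^2\big)+\int_L\big(\mathbf 1_{\{W+\psi\ne0\}}-\mathbf 1_{\{W\ne0\}}\big).\tag{5.2}$$
In particular, the even extension of $W$ is harmonic off $I$. It is continuous and vanishes on $I$.

**Step 3: $W$ takes values in a line.** Suppose first that $I$ is unbounded. Then $b=0$. For any vector $c$, the functions $(c\cdot W)_\pm$ are subharmonic and $O(|z|^{1/2})$ at infinity. On discs centred at a point of $I$, the quantity
$$R^{-4}\int_{B_R}|\nabla(c\cdot W)_+|^2\int_{B_R}|\nabla(c\cdot W)_-|^2$$
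is nondecreasing in $R$ [ACF]. By Caccioppoli's inequality it is $O(R^{-2})$. So $c\cdot W$ has one sign; compare the phase separation argument in [AP]. In case (E), choose $c\ne0$ orthogonal to $W(0,1)$. The strong maximum principle gives $c\cdot W\equiv0$.

Suppose next that $I$ is bounded. Then $W=bxe_2+\beta\log|z|+O(1)$ at infinity, for some constant $\beta$. In (5.2) take $\psi=M\beta\zeta$, where $M>0$ and $\zeta$ is a radial cutoff equal to $1$ on a disc containing $I$. This gives
$$0\le-2\pi aM|\beta|^2+aM^2|\beta|^2\int_{\mathbb H}|\nabla\zeta|^2+\mathcal H(I).$$
A logarithmic cutoff makes the integral arbitrarily small. Since $M$ is arbitrary, $\beta=0$.

A bounded harmonic function on $\mathbb R^2\setminus I$ that vanishes continuously on $I$ is zero. If $b=0$, this gives $W\equiv0$, which is impossible for bounded $I$. So we are in case (E), $b\ne0$, and $W_1\equiv0$.

**Step 4: $I$ is connected.** We derive a version of Léger's formula [Lé]. Composing $W$ with $(x+\varepsilon\varphi(x,y),y)$ in (5.2) gives
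$$a\int_{\mathbb H}\big((|W_x|^2-|W_y|^2)\varphi_x+2W_x\cdot W_y\,\varphi_y\big)=\int_{L\setminus I}\varphi_x\qquad\text{for }\varphi\in C_c^\infty(\mathbb R^2).$$
Let $\omega$ be the Poisson extension of $\mathbf 1_{L\setminus I}$. The right side equals $\lim_{\epsilon\downarrow0}\int_{\{y>\epsilon\}}(\omega_x\varphi_y-\omega_y\varphi_x)$. Therefore the holomorphic function
$$p=a\,(W_x-iW_y)\cdot(W_x-iW_y)+\omega_y+i\omega_x-ab^2$$
has $\operatorname{Im}p(\cdot,y)\to0$ in distributions as $y\downarrow0$. Here the dot product is bilinear.

By reflection $p$ is entire, and $|p|\le C(|y|^{-1}+|y|^{-1/2})$. The mean value inequality for $|p|^{1/2}$ on large discs gives $p=0$. Thus
$$a|j'|^2=ab^2-\omega_y>0\qquad\text{on }L\setminus I,\tag{5.3}$$
where the strict inequality follows from Hopf's lemma and $\mathcal H(I)>0$.

By Step 3 and Rolle's theorem, $L\setminus I$ has no bounded component. This proves (2). If $b=0$, Step 3 shows that $I$ is unbounded, so it is $L$ or a half-line.

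**Step 5: the tip.** Let $I=[0,\infty)$. Mapping the slit plane to a half-plane and using the growth bound gives $W=k\operatorname{Im}\sqrt z$ for a constant $k$. By (5.3), $|k|^2=4/(\pi a)$. This finishes case (A).

In case (E) we obtain
$$f'=\frac{K_I}{\sqrt{2\pi z}},\qquad h'=\frac{K_{II}}{\sqrt{2\pi z}},\qquad K_I^2+K_{II}^2=E' .$$
It remains to show that $K_{II}=0$. This is also proved in [LLN], using kinked cracks. We give a short direct argument.

First deform $U$ by the flow of $\zeta(r)e_2$, where $\zeta$ is a cutoff equal to $1$ near $0$. The length is unchanged to first order. The first variation of the elastic energy is the classical integral [BR]
$$-\int_{\partial B_1}(Q\nu_2-\sigma\nu\cdot\partial_2U)=2K_IK_{II}/E'.$$
Hence $K_IK_{II}=0$.

Next move the crack to the graph of $\varepsilon\varphi$, where $\varphi\in C_c^\infty(-\infty,0)$, continuing $U$ analytically from each side. The two continuations are opposite, so the energy density does not change. Add $\varepsilon w$, where $w$ has compact support, is constant near $0$, and extends smoothly across the crack from each side. On the upper face,
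$$\sigma e_2=0,\qquad\sigma_{11}=-sr^{-1/2},\qquad s=K_{II}\sqrt{2/\pi}.$$
The term of order $\varepsilon$ in the energy vanishes by equilibrium. The term of order $\varepsilon^2$ gives
$$0\le\frac12\int(\varphi')^2dx+s\int\varphi\,r^{-1/2}(\partial_1w_1^++\partial_1w_1^-)\,dx+\int Q(e(w)).\tag{5.4}$$
For $\chi\in C_c^\infty(\mathbb R)$ and $q\in\mathbb R$, take
$$\varphi=r^{1/2}\chi(\log r),\qquad w=q\Big(-e_1\int_{\log r}^\infty\chi+\chi(\log r)G(\theta)\Big),$$
where $G'=\sin\theta\,e_r-\frac{\lambda}{\lambda+2\mu}\cos\theta\,e_\theta$. Then
$$e(w)=\frac{q\chi\cos\theta}r\Big(e_r\otimes e_r-\frac\lambda{\lambda+2\mu}e_\theta\otimes e_\theta\Big)+O\Big(\frac{|\chi'|}r\Big),$$
and the matrix in parentheses has $Q=E'/2$.

Let $\int\chi^2=1$ and $\int(\chi')^2\to0$. Then (5.4) becomes
$$0\le\tfrac18-2sq+\tfrac{\pi E'}2q^2\qquad\text{for all }q.$$
So $s^2\le\pi E'/16$, that is, $K_{II}^2\le\pi^2E'/32<E'$. Thus $K_I\ne0$, and so $K_{II}=0$. ∎

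## 6. Compactness and a covering lemma

### The opening of a flat crack

Let $(u,K)$ be stable. Call a disc $B$ of radius $r$ *light* if $\mathcal H(K\cap B)/r$ is small enough that (T1) gives $|\omega|\le|B|/100$. By (T1), Korn's inequality and (2.2), there is then a rigid motion $a_B$ with
$$\int_{B\setminus\omega}|u-a_B|^2\le Cr^3.\tag{6.1}$$
If $B,B'$ are light and $|B\cap B'|\ge\frac1{16}\max(|B|,|B'|)$, it follows that $|a_B-a_{B'}|\le C\sqrt r$ on $10B$.

Say that $K$ is *$\eta$-flat in $B_r(z)$ with normal $\nu$* if
$$\mathcal H\big(\{x\in K\cap B_r(z):|(x-z)\cdot\nu|>\eta r\}\big)\le\eta r.$$
Put $B^\pm(z,\rho)=B_{\rho/2}(z\pm\rho\nu)$. When both discs are light, define the *opening* to be the rigid motion
$$A(z,\rho)=a_{B^+(z,\rho)}-a_{B^-(z,\rho)}.$$

Suppose that $K$ is $\eta$-flat in $B_r(z)$ for all $r\le2\rho$, with $\eta$ small. Then
$$|A(z,\rho)-A(z,\rho')|\le C\sqrt\rho\quad\text{on }B_\rho(z),\qquad\text{for }\rho/2\le\rho'\le\rho.\tag{6.2}$$
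If also $K$ has density $0$ at $z$, then $B_{2r}(z)$ is light for small $r$. Comparing it with $B^\pm(z,r)$ and summing (6.2) over dyadic scales gives
$$|A(z,\rho)(z)|\le C\sqrt\rho.\tag{6.3}$$

In the next statement $\nu=e_2$ and $L=\{x_2=0\}$.

**Proposition 8.** *Let $(u_n,K_n)$ be stable in discs exhausting $\mathbb R^2$, with defects $D_n$ and openings $A_n$. Suppose that for all $R,h>0$,*
$$D_n(B_R)\to0,\qquad\mathcal H(K_n\cap B_R\cap\{|x_2|>h\})\to0.$$
*Along a subsequence, $\mathcal H\llcorner K_n\overset*\rightharpoonup\mathcal H\llcorner(L\setminus I)$ for a closed connected set $I\subset L$, and one of the following holds.*

* *(a) The openings $A_n(0,1)$ are bounded. Modulo rigid motions, $u_n\to U$ locally in measure and $e(u_n)\to e(U)$ in $L^2_{\rm loc}$, where $U$ is a flat minimizer with ligament $I$.*
* *(b) $|A_n(0,1)|\to\infty$, and $I$ has at most one point.*

*In both cases, if $z_n\to z\in L$ and $\limsup_n|A_n(z_n,\rho)(z_n)|\le C\sqrt\rho$ for every $\rho\le1$, then $z\in I$.*

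*Proof.* Comparison with $0$ in discs bounds the energies and lengths locally. Subtract $a_{B^-(0,1)}$ from $u_n$, and abbreviate $A_n=A_n(0,1)$. Apply (T1) on an exhaustion of each open half-plane. Along a subsequence, $u_n-A_n\mathbf 1_{\{x_2>0\}}$ converges locally in measure to a field $\tilde U$, and the strains converge weakly. By Korn's inequality, $\tilde U$ is $H^1$ on half-discs.

If $A_n\to A$, put $U=\tilde U+A\mathbf 1_{\{x_2>0\}}$ and $K=J_U$.

If $|A_n|\to\infty$, we may assume $A_n/|A_n|\to\hat A\neq0$. Put $U=\tilde U$, $K=L$ and $I=L\cap\{\hat A=0\}$. This set has at most one point.

Apply (T2) to $u_n$ in the first case, and to $u_n/|A_n|$ in the second. For every bounded open set $O$ we get
$$\liminf_n\mathcal H(K_n\cap O)\ge\mathcal H(K\cap O).\tag{6.4}$$

For the upper bound, fix $\rho$. In the first case let $V$ be any competitor for $U$ in $B_\rho$, and set $V_n=V$ and $J=J_V$. In the second case set $V=U$, $V_n=U+A_n\mathbf 1_{\{x_2>0\}}$ and $J=L$.

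Divide the annulus $B_{\rho+h}\setminus\overline{B_\rho}$ into the two parts $P^\pm$ where $\pm x_2>h$, and a remainder $S$. The perimeter of $S$ is at most $Ch$. On $P^\pm$, (T1) gives fields $v_n$ and exceptional sets $\omega_n$ with $\mathcal H(\partial^*\omega_n)\to0$. By Korn and Rellich, $v_n-V_n\to0$ in $L^2(P^\pm)$.

Let $\zeta$ be a cutoff between $B_\rho$ and $B_{\rho+h}$. Define a competitor equal to

* $V_n$ in $B_\rho$, and $u_n$ outside $B_{\rho+h}$;
* $\zeta V_n+(1-\zeta)v_n$ in $P^\pm\setminus\omega_n$;
* $0$ on $S\cup\omega_n$.

The gluing creates length at most $Ch+o(1)$. By convexity, the energy in the annulus is at most that of $u_n$, plus that of $U$, plus $o(1)$. Let $n\to\infty$ and then $h\to0$. We obtain
$$\limsup_n\Big(\int_{B_\rho}Q(e(u_n))+\mathcal H(K_n\cap B_\rho)\Big)\le\int_{B_\rho}Q(e(V))+\mathcal H(J\cap B_\rho).$$
With $V=U$, this and (6.4) give convergence of the measures and strong convergence of the strains. In the first case, general $V$ shows that $U$ is a flat minimizer, so Proposition 7 applies.

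We now prove the last assertion. In case (b), $A_n(z_n,1)-A_n$ is bounded, so $\hat A(z)=0$. In case (a), pass to the limit in (6.1) on the discs $B^\pm(z_n,\rho)$. The limiting rigid motions $a_\rho^\pm$ satisfy $|a_\rho^+(z)-a_\rho^-(z)|\le C\sqrt\rho$. By Proposition 7(1), $a_\rho^\pm(z)\to U^\pm(z)$ as $\rho\to0$. Hence $z\in I$. ∎

**Lemma 9.** *Let $\vartheta=2^{-20}$. There is $\eta\in(0,\varepsilon_1/2)$ with the following property. Let $(u,K)$ be stable in $\Omega$, let $\rho>0$, and let $\nu$ be a unit vector. Suppose that each point $z$ of a set $Z$ satisfies $B_{\rho/\eta}(z)\Subset\Omega$ and:*

1. *for all $r\le\rho/\eta$, $K$ is $\eta$-flat in $B_r(z)$ with normal $\nu$, and $D(B_r(z))\le2\eta r$;*
2. *$K$ has density $0$ at $z$;*
3. *$\mathcal H(K\cap B_r(z))\ge\varepsilon_1r$ for $r=\vartheta\rho/8$.*

*Then for each $z_0\in Z$, the set $Z\cap B_\rho(z_0)$ is covered by two discs of radius $\vartheta\rho$ centred in $Z$.*

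*Proof.* Otherwise there are counterexamples with $\eta_n\to0$. Normalize them so that $z_0=0$, $\rho=1$ and $\nu=e_2$. Each contains three points of $Z\cap B_1$ at mutual distances at least $\vartheta$. Apply Proposition 8, and let $z^1,z^2,z^3$ be limits of these points.

By (3), each $z^i$ is within $\vartheta/8$ of $\overline{L\setminus I}$. By (1), the limit measure in $B_1(z^i)$ is carried by the horizontal line through $z^i$. So $z^i\in L$. By (2), (6.3) and the last assertion of Proposition 8, $z^i\in I$.

Thus each $z^i$ is within $\vartheta/8$ of an endpoint of the interval $I$. There are at most two endpoints, so two of the points are within $\vartheta/4$ of each other. This is a contradiction. ∎

## 7. Near a typical point the crack is young

For $x\in\Gamma_c$ put
$$t_k(x)=\delta_k\lfloor\tau(x)/\delta_k\rfloor,\qquad d_k(x,r)=\frac{\mathcal H(\Gamma(t_k(x))\cap B_r(x))}r.$$
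Note that $(t_k(x),t_{k+1}(x))\in\mathcal P_k$.

**Proposition 10.** *For a.e. $x\in\Gamma_c\cap\Omega$,*
$$\lim_{k\to\infty}\ \sup_{r\le\delta_k^{9/8}}d_k(x,r)=0.$$

*Proof.* We regard $\mathcal H$ as an outer measure, so the sets below need not be measurable. Take $\eta$ from Lemma 9, and a finite $\eta/2$-net $\mathcal V$ of unit vectors. Let $C_2=20C_1$, and fix $\gamma\in(0,1/3)$ with $C_2\sqrt\gamma\le\eta/4$. Let $k_0$ be so large that
$$C_2\delta_{k_0}^{1/8}\le\eta/4,\qquad(\delta_{k+1}/\delta_k)^{11/10}\le\gamma\quad\text{for }k\ge k_0 .$$

For $r_0>0$, let $G=G(k_0,r_0)$ be the set of $x\in\Gamma_c$ such that:

* $B_{r_0}(x)\Subset\Omega$, (P1)–(P3) hold, and (3.3) holds for all $k\ge k_0$;
* $r\le\mathcal H(\Gamma(T)\cap B_r(x))\le3r$ and $d_{k_0}(x,r)\le\eta/2$ for all $r\le r_0$;
* for some $\nu(x)\in\mathcal V$, $\Gamma(T)$ is $\eta$-flat in $B_r(x)$ with normal $\nu(x)$ for all $r\le r_0$.

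Define
$$R_k=r_0(\delta_k/\delta_{k_0})^{11/10},\qquad G_k=\{x\in G:d_j(x,R_j)\le\varepsilon_1\text{ for }k_0<j\le k\}.$$
We will show that few points are lost in passing from $G_k$ to $G_{k+1}$.

**Step 1: the old crack is small.** For $x\in G_k$ and $k_0\le i\le k$, we claim that
$$d_k(x,r)\le d_i(x,r)+C_2\big((r/R_k)^{1/2}+\delta_i^{1/8}\big)\qquad\text{for }r\le R_k/3.\tag{7.1}$$
With $i=k_0$, this implies
$$d_k(x,r)\le\eta\qquad\text{for }r\le\gamma R_k.\tag{7.2}$$

We argue by induction. If (7.2) holds at level $j<k$, then Lemma 6 applies in $B_{R_{j+1}}(x)$, with $K=\Gamma(t_{j+1}(x))$ and $K_0=\Gamma(t_j(x))$. It gives
$$d_{j+1}(x,r)\le d_j(x,r)+C_1\big((r/R_{j+1})^{1/2}+\delta_j^{1/8}\big).$$
Both $R_j$ and $\delta_j$ at least halve at each step. Summing over $j$ proves (7.1).

**Step 2: nearby points break at nearby times.** Let $x,x'\in G_k$ with $|x-x'|\le R:=\gamma R_k/2$. We claim that $t_k(x)=t_k(x')$.

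Suppose instead that $t':=t_k(x')+\delta_k\le t_k(x)$. By (7.2) at $x$,
$$\mathcal H(\Gamma(t')\cap B_R(x'))\le2\eta R\le\varepsilon_1R.$$
Apply Lemma 6 at $x'$, using $(t_k(x'),t')\in\mathcal P_k$. It shows that the upper density of $\Gamma(t')$ at $x'$ is at most $\eta<1$. Since $t'>\tau(x')$, this contradicts (P3).

**Step 3: counting tips.** Let $x\in G_k\setminus G_{k+1}$. Then
$$d_{k+1}(x,\rho)>\varepsilon_1\qquad\text{for all }\rho\in[R_{k+1}/\gamma,\ \gamma R_k].\tag{7.3}$$
Otherwise Lemma 6 in $B_\rho(x)$ would give $d_{k+1}(x,R_{k+1})\le3\eta/2\le\varepsilon_1$.

Fix a time $t$ and $\nu\in\mathcal V$, and let
$$Z=\{x\in G_k\setminus G_{k+1}:t_{k+1}(x)=t,\ \nu(x)=\nu\}.$$
By (2.1), (3.3) and (7.2), $D_t(B_r(x))\le2\eta r$ for $x\in Z$ and $r\le\gamma R_k$. By (P3), $\Gamma(t)$ has density $0$ at every point of $Z$.

Put $\rho_l=\vartheta^l\eta\gamma R_k$, and let $n$ be the first index with $\vartheta\rho_n/8<R_{k+1}/\gamma$. By (7.3), Lemma 9 applies at each of the scales $\rho_0,\dots,\rho_{n-1}$. So for $z\in Z$, the set $Z\cap B_{\rho_0}(z)$ is covered by $2^n$ discs of radius $\rho_n$ centred in $Z$. Since $2^n=(\rho_0/\rho_n)^{1/20}$,
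$$\mathcal H(Z\cap B_{\rho_0}(z))\le3\cdot2^n\rho_n\le C\rho_0(R_{k+1}/R_k)^{19/20}.$$

By the lower length bound in the definition of $G$, the set $G_k$ is covered by at most $4m(T)/\rho_0$ discs of radius $\rho_0/2$. By Step 2, $t_{k+1}$ takes at most $\delta_k/\delta_{k+1}$ values on the part of $G_k$ in each such disc. Summing over discs, times and normals gives
$$\mathcal H(G_k\setminus G_{k+1})\le C\Big(\frac{\delta_{k+1}}{\delta_k}\Big)^{\frac{11}{10}\cdot\frac{19}{20}-1}\le C\delta_k^{1/100}.\tag{7.4}$$
The constant is independent of $k$, $k_0$ and $r_0$.

**Step 4: conclusion.** Let $x\in\bigcap_kG_k$. We have $\delta_k^{9/8}/R_k\to0$, and by (P3), $d_i(x,r)\to0$ as $r\to0$ for each fixed $i$. So (7.1) bounds the upper limit in the proposition by $C_2\delta_i^{1/8}$ for every $i\ge k_0$. The limit is therefore zero.

By (7.4), the points of $G(k_0,r_0)$ where the proposition fails have measure at most $C\sum_{k\ge k_0}\delta_k^{1/100}$. As $r_0\downarrow0$, the sets $G(k_0,r_0)$ increase to the set of points of $\Gamma_c\cap\Omega$ satisfying (P1)–(P3), and (3.3) for all $k\ge k_0$. By Lemma 4, these sets in turn increase to a set of full measure as $k_0\to\infty$. The bound tends to zero, which finishes the proof. ∎

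## 8. Proof of the main results

**Lemma 11.** *For a.e. $x\in\Gamma_c$, the set $\Gamma(\tau(x))$ has neither density $0$ nor density $1$ at $x$.*

*Proof.* For $x\in\Gamma_c$ we have $\Gamma(\tau(x))=\{\tau\le\tau(x)\}$ up to a null set. Fix $r_0$, and let $Y$ be the set of $x\in\Gamma_c$ such that
$$\mathcal H(B_r(x)\cap\{\tau\le\tau(x)\})\le r/4\qquad\text{for all }r\le r_0.$$
Let $B$ be a disc of radius $r\le r_0/2$ that meets $Y$. Choose $x_i\in Y\cap B$ with $\tau(x_i)\uparrow\sup_{Y\cap B}\tau$. The level sets of $\tau$ in $\Gamma_c$ are null, so
$$\mathcal H(Y\cap B)\le\lim_i\mathcal H(B\cap\{\tau\le\tau(x_i)\})\le r/2.$$
A subset of a rectifiable set of finite length has density $1$ at almost all of its points. Hence $Y$ is null, and density $0$ is excluded.

The same argument with $\{\tau\ge\tau(x)\}$, together with (P2), excludes density $1$. ∎

*Proof of Theorem 1.* Let $x$ satisfy (P1)–(P3), Proposition 10 and Lemma 11. Put $t=\tau(x)$, and choose coordinates in which the tangent line at $x$ is horizontal.

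**Asymptotic minimality.** For small $r$, choose $k$ with $\delta_{k+1}^{9/8}<r\le\delta_k^{9/8}$. Then $r>\delta_k^{45/32}$, and $45/32<3/2$. By (P1), $m(t)-m(t_k(x))\le C_x\delta_k$. Lemma 3, (2.1) and Proposition 10 give
$$D_t(B_r(x))\le C_x\delta_k^{3/2}+r\,d_k(x,r)=o(r).\tag{8.1}$$
So Proposition 8 applies to every sequence of rescalings of $(u(t),\Gamma(t))$ at $x$.

**The origin lies in the closure of every limit crack.** Suppose that $\mathcal H(\Gamma(t)\cap B_R(x))\le\varepsilon_1R$ for arbitrarily small $R$. Then (8.1) and Lemma 6, with $K_0=\emptyset$, show that $\Gamma(t)$ has density $0$ at $x$. Lemma 11 excludes this. Hence $0\in\overline{L\setminus I}$ for every blow-up.

**The origin lies in every limit ligament.** By (6.2), $A(x,\rho)(x)$ converges to some $A_0$, with error $O(\sqrt\rho)$. Also by (6.2), $|\nabla A(x,\rho)|\le C\rho^{-1/2}$ for small $\rho$.

If $A_0\ne0$, every blow-up is of type (b). Then $\Gamma(t)$ has density $1$ at $x$, which Lemma 11 excludes. Therefore $A_0=0$, and
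$$|A(x,\rho)|\le C\sqrt\rho\quad\text{on }B_\rho(x),\qquad\text{for all small }\rho.\tag{8.2}$$
So every blow-up is of type (a), with limit a flat minimizer $U$, and $0\in I$.

**Identification.** Fix $R>0$, and pass to the limit in (6.1) on the discs $B^\pm(0,R)$. By Proposition 7(1), the limiting rigid motions satisfy $|\nabla a_R^\pm-S^\pm|\le CR^{-1/2}$. By (8.2), $|\nabla a_R^+-\nabla a_R^-|\le CR^{-1/2}$. Letting $R\to\infty$ gives $S^+=S^-$.

By Proposition 7(3), $I$ is a half-line with endpoint $0$. Up to a rigid motion, $U$ is therefore $\pm U_*$ in one of two orientations.

**Uniqueness.** The curve $r\mapsto r^{1/2}e(u(t))(x+r\,\cdot)$ is continuous in $L^2_{\rm loc}$, and precompact as $r\to0$. Its set of limit points is thus connected. This set has at most four elements, so it is a single point. The limit strain determines the limit crack, and determines $U$ up to a rigid motion. ∎

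*Proof of Corollary 2.* Part (2) holds because the blow-up above is a flat minimizer.

For part (1), cover almost all of $\Gamma_c\cap\Omega$ by countably many $C^1$ arcs. At almost every point, the arc has the tangent line given by Theorem 1. Call the direction of the limit crack *behind*, and the opposite direction *ahead*.

Let $B_{xy}$ be the disc with diameter $[x,y]$. By Theorem 1 there is $r_x>0$ such that, for $y$ on the arc with $0<|x-y|<r_x$, the length $\mathcal H(\Gamma(\tau(x))\cap B_{xy})$ is less than $|x-y|/2$ if $y$ is ahead of $x$, and greater than $|x-y|/2$ if $y$ is behind.

Divide the points into countably many sets. Each set should lie on one short subarc, have a common orientation, and have diameter smaller than $r_x$ for all of its points $x$. If $y$ is ahead of $x$ in such a set, then
$$\mathcal H(\Gamma(\tau(x))\cap B_{xy})<\mathcal H(\Gamma(\tau(y))\cap B_{xy}).$$
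By irreversibility, $\tau(x)<\tau(y)$. ∎
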